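\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\Op}{\mathrm{Op}}

\begin{document}
\begin{center}
{\Large\bf Best exponential decay rate for the vectorial wave equation\\ with discontinuous damping}

\medskip Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For a smooth matrix-valued damping term on a closed manifold, Klein expressed the best decay rate of the energy through the spectrum of the generator and a matrix cocycle over the geodesic flow. We determine this rate for a class of discontinuous damping terms which includes all piecewise uniformly continuous ones with Lipschitz interfaces. Geodesics may run along the discontinuities. The matrix cocycle must then be replaced by a damped Schr\"odinger evolution in the directions normal to the geodesic, and this evolution gives the essential norm of the wave semigroup exactly, at every time. As a consequence, the Burq--G\'erard conjecture on strong stabilization holds for the scalar damping terms of our class, on every closed manifold. We also show that jumps produce high frequency overdamping in the scalar equation.
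\end{abstract}

\section{Introduction}

Fix a closed, connected, smooth Riemannian manifold $(M,g)$ of dimension $d$, and a bounded Borel map $a$ from $M$ to the positive semidefinite Hermitian $n\times n$ matrices. We write $|\cdot|$ for the Euclidean norm and its operator norm, and $\|a\|=\sup|a|$. We study the system
\begin{equation}\label{eq:wave}
(\partial_t^2-\Delta+2a(x)\partial_t)u=0,\qquad (u,\partial_tu)_{|t=0}=(u_0,u_1)\in H=H^1(M)^n\oplus L^2(M)^n .
\end{equation}
The squared norm on $H$ is $\|\nabla u_0\|^2+\|u_0\|^2+\|u_1\|^2$. The generator of \eqref{eq:wave} and the energy of a solution are
\[
A_a=\begin{pmatrix}0&\mathrm{Id}\\ \Delta&-2a\end{pmatrix},\qquad
E(u,t)=\frac12\int_M|\partial_tu|^2+|\nabla u|^2\dd x .
\]
One speaks of \emph{strong stabilization} when $E(u,t)\le Ce^{-\beta t}E(u,0)$ for some $C,\beta>0$, all solutions and all $t\ge0$. We want to find the best $\beta$ when $a$ has jumps, as it does when a damping material fills only part of $M$.

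\begin{definition}
The damping term $a$ is \emph{tame} if for every $\eta>0$ there is $\theta>0$ such that each ball of radius $\varrho\le1$ contains a ball of radius $\theta\varrho$ on which the oscillation of $a$ is at most $\eta$.
\end{definition}

Continuous functions are tame. So is any function that is uniformly continuous on each piece of a finite partition of $M$ into Lipschitz domains, or more generally into sets with porous boundaries, such as snowflakes. The definition says nothing about how geodesics meet the discontinuities.

Put $m=d-1$. An orthonormal frame $p=(x;e_0,\dots,e_m)$ determines the unit speed geodesic $\gamma_p$ issued from $(x,e_0)$, parallel vector fields $e_j(t)$ along it, and Fermi coordinates
\[
F_p(t,y)=\exp_{\gamma_p(t)}\big(y_1e_1(t)+\dots+y_me_m(t)\big),\qquad (t,y)\in\R\times\R^m .
\]
When $d=1$, the space $\R^m$ is a point of mass one.

\begin{theo}\label{th:stab}
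Let $n=1$ and let $a$ be tame. Strong stabilization holds if and only if, for some $T>0$,
\begin{equation}\label{GGCC}\tag{GGCC}
\liminf_{\eps\to0}\ \inf_p\int_0^T\!\!\int_{|y|\le1}a(F_p(t,\eps y))\dd y\dd t>0 .
\end{equation}
\end{theo}

For continuous $a$ this is the geometric control condition of \cite{RT,BLR}. In general it says that the averages of $a$ over thin geodesic tubes of length $T$ are bounded below. Burq and G\'erard \cite{BG} introduced it, proved that it is necessary for every bounded $a\ge0$, and conjectured that it is sufficient. They proved sufficiency for polygonal damping on flat two-dimensional tori. Rouveyrol \cite{Ro} treated polyhedra in flat tori under a stronger condition. Jaye and Sethi \cite{JS} proved the conjecture on $\mathbf T^2$ for $a\in H^{1/2}\cap L^\infty$, a class which neither contains ours nor is contained in it. The hemisphere is due to Lebeau, and Zhu \cite{Zh} extended that result to Zoll surfaces of revolution. We shall deduce Theorem \ref{th:stab} from a formula for the decay rate.

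\begin{definition}
The best decay rate $\alpha$ is the supremum of the real numbers $\beta$ for which some $C$ gives $E(u,t)\le Ce^{-\beta t}E(u,0)$ for all solutions and all $t\ge0$.
\end{definition}

Let $D(R)$ be the supremum of $\operatorname{Re}\lambda$ over the eigenvalues of $A_a$ with $|\lambda|>R$, and let $D_0$ and $D_\infty$ be its limits as $R\to0^+$ and $R\to\infty$. Define the matrices $G_t(p)$ by $\partial_tG_t=-a(\gamma_p(t))G_t$ and $G_0=\mathrm{Id}$, and set
\[
C(t)=-\frac1t\ln\sup_p|G_t(p)|,\qquad C_\infty=\lim_{t\to\infty}C(t).
\]
For smooth $a$, Klein \cite[Theorem 3]{Kl} proved that
\begin{equation}\label{eq:klein}
\alpha=2\min\{-D_0,C_\infty\},
\end{equation}
extending the scalar theorem of Lebeau \cite{Le}. We shall see that \eqref{eq:klein} fails for the indicator function of an open hemisphere. A wave of frequency $h^{-1}$ which follows a geodesic spreads over a width $\sqrt h$, so it feels the values of $a$ on all sides of that geodesic. The next definition records these values.

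\begin{definition}
A pair $(p,b)$, with $b$ a bounded matrix function on $\R\times\R^m$, is a \emph{profile} of $a$ if there are frames $p_k\to p$ and positive numbers $\eps_k\to0$ such that $a(F_{p_k}(t,\eps_ky))\to b(t,y)$ weak-$*$ in $L^\infty$.
\end{definition}

Let $R_p(t)$ be the symmetric $m\times m$ curvature matrix for which the normal Jacobi equation along $\gamma_p$ reads $J''+R_pJ=0$. We denote by $U_t(p,b)$ the propagator on $L^2(\R^m)^n$, from time $0$ to time $t$, of
\begin{equation}\label{eq:schr}
\partial_t\psi=-i\mathcal H_p(t)\psi-b(t,y)\psi,\qquad
\mathcal H_p(t)=-\tfrac12\Delta_y+\tfrac12\langle R_p(t)y,y\rangle .
\end{equation}
It is a contraction for $t\ge0$. Taking the supremum over all profiles, we put
\[
Q(t)=-\frac1t\ln\sup_{(p,b)}\|U_t(p,b)\|,\qquad Q_\infty=\lim_{t\to\infty}Q(t).
\]
In our main result, $\|\cdot\|_\ess$ is the distance to the compact operators.

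\begin{theo}\label{th:main}
Let $a$ be tame, with $d$ and $n$ arbitrary. The limit $Q_\infty$ exists, equals $\sup_{t>0}Q(t)$, and
\[
\alpha=2\min\{-D_0,Q_\infty\}.
\]
Furthermore:
\begin{description}
\item[(i)] $\|e^{tA_a}\|_\ess=e^{-tQ(t)}$ for every $t>0$.
\item[(ii)] $Q_\infty\le-D_\infty$.
\item[(iii)] If each geodesic meets the discontinuity set of $a$ for a null set of times, then $Q(t)=C(t)$ for every $t>0$.
\end{description}
\end{theo}

By (iii), the theorem contains \eqref{eq:klein} and extends it unchanged to continuous damping terms and to jumps which no geodesic follows. For polygonal damping on a surface, Proposition \ref{pr:polygon} reduces $Q(t)$ to one explicit equation per geodesic.

The essential spectrum of hyperbolic semigroups with regular coefficients was studied by Koch and Tataru \cite{KT}. For the related high frequency observability constant of a measurable set, Humbert, Privat and Tr\'elat \cite{HPT} give upper and lower bounds which agree in the absence of grazing rays. We know of no earlier exact formula for the high frequency decay rate in the presence of such rays.

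\begin{remark}
The role of the scale $\sqrt h$ is known from \cite{BZ,Zh,BG,Ro}. The last two papers also point to work of Burq on waves concentrating at exactly this scale; see his lecture \cite{Bu}. We do not treat manifolds with boundary, and we do not settle the Burq--G\'erard conjecture for arbitrary bounded $a$.
\end{remark}

\paragraph{High frequency overdamping.}
Klein found that $C_\infty(\lambda a)$ can decrease as $\lambda$ grows when $n>1$. For $n=1$ it is linear in $\lambda$. The quantity $Q_\infty$ can decrease even for a single equation.

\begin{proposition}\label{pr:hemisphere}
Let $a$ be the indicator function of an open hemisphere of the unit sphere $S^2$. Then $\alpha(\lambda a)>0$ and $Q_\infty(\lambda a)>0$ for every $\lambda>0$, and $Q_\infty(\lambda a)=O(\lambda^{-1/2})$ as $\lambda\to\infty$.
\end{proposition}

Here $C_\infty(\lambda a)=0$ because of the equator, so \eqref{eq:klein} is false. If one discards the equator, the geodesic averages give $\lambda/2$, which for large $\lambda$ is not the high frequency rate either.

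\medskip
Section \ref{s:prop} shows that wave packets evolve according to \eqref{eq:schr}. Section \ref{s:rate} shows that no high frequency solution is damped less than these packets, and proves the two theorems. Section \ref{s:behavior} deals with polygons and with the hemisphere.

\section{Propagation of wave packets}\label{s:prop}

From now on $a$ is tame. We write $D=-i\partial$ and
\[
\Lambda=\sqrt{1-\Delta},\qquad V(t)=e^{t(-i\Lambda-a)}\quad\text{on }L^2(M)^n .
\]
Given $p_k\to p$, $\eps_k\to0$ and a function $c$ on $M$, we set $c^{(k)}(t,y)=c(F_{p_k}(t,\eps_ky))$.

We use standard facts on quadratic Hamiltonians \cite{CR}. The operator $U^0_t=U_t(p,0)$ is unitary. It acts on $\mathcal S$, $L^2$ and $\mathcal S'$, with strongly continuous dependence on $t$ and on the coefficient $R_p$. For $z=(z',z'')\in\R^{2m}$, let $W(z)f(y)=e^{iz''\cdot(y-z'/2)}f(y-z')$. Let $J_z$ be the Jacobi field with $(J_z(0),J_z'(0))=z$. The map $\Phi_tz=(J_z(t),J_z'(t))$ preserves volume, and $U_t^0W(z)=W(\Phi_tz)U_t^0$. By Duhamel's formula,
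\begin{equation}\label{eq:cov}
W(\Phi_tz)^*\,U_t(p,b)\,W(z)=U_t(p,b^z),\qquad\text{where } b^z(t,y)=b(t,y+J_z(t)).
\end{equation}

Tameness enters only through the following lemma.

\begin{lemma}\label{le:reg}
Let $\eta>0$. For small $r>0$ there are a $C/r$-Lipschitz damping term $a_r$, with $\|a_r\|\le\|a\|$, and a $1/r$-Lipschitz function $w_r:M\to[0,1]$ such that
\begin{equation}\label{eq:reg}
|a-a_r|\le\eta+\|a\|w_r .
\end{equation}
There are also $\kappa\in(0,1]$ and $C_0$, depending on $\eta$, with the following property. If $r_k/\eps_k\to\delta>0$, every weak-$*$ limit of $w_{r_k}^{(k)}$ belongs to the class $\mathcal W(\delta)$ of measurable $\omega:\R\times\R^m\to[0,1]$ such that, for almost every $t$, the function $\omega(t,\cdot)$ is $1/\delta$-Lipschitz and
\begin{equation}\label{eq:sparse}
\int_{|y-y_0|\le\varrho}\omega(t,y)\dd y\le C_0\,\delta^\kappa\varrho^{m-\kappa}\qquad\text{for all }y_0\in\R^m,\ \varrho>0 .
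\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma(r)$ be the open set of those $x$ for which the oscillation of $a$ on $B(x,r)$ exceeds $\eta$. Put $w_r=(1-\operatorname{dist}(\cdot,\Sigma(r))/r)_+$, so that $\mathbf 1_{\Sigma(r)}\le w_r\le\mathbf 1_{\Sigma(2r)}$. Put $a_r=\sum\theta_ja(x_j)$, where $(\theta_j)$ is a $C/r$-Lipschitz partition of unity subordinate to balls $B(x_j,r)$ of bounded overlap. Then \eqref{eq:reg} holds.

Fix a finite atlas. By tameness there is an integer $N\ge2$ such that, when a small coordinate cube of side $s$ is cut into $N^d$ equal cubes, one of them misses $\Sigma(r)$ for all $r\le s/N$. Repeat this on the remaining cubes as long as their side is at least $Nr$. With $N^{-\kappa}=1-N^{-d}$ we obtain, for all small $r$ and $\varrho$,
\[
\operatorname{vol}\big(\Sigma(2r)\cap B(x,\varrho)\big)\le Cr^\kappa\varrho^{d-\kappa}.
\]
Now fix $y_0$, $\varrho$ and a bounded interval $I$, and cover $I$ by $O(|I|/(\varrho\eps_k))$ intervals $I'$ of length $\varrho\eps_k$. For large $k$, the map $F_{p_k}(t,\eps_ky)$ embeds $I'\times B(y_0,\varrho)$ in a ball of radius $4\varrho\eps_k$, with Jacobian comparable to $\eps_k^m$. Therefore
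\[
\int_I\int_{B(y_0,\varrho)}w_{r_k}^{(k)}\le C|I|\,(r_k/\eps_k)^\kappa\varrho^{m-\kappa}.
\]
Passing to the limit and shrinking $I$ gives \eqref{eq:sparse}, first for rational $y_0,\varrho$ and then for all. The Lipschitz bound also passes to the limit.
\end{proof}

\begin{lemma}\label{le:shift}
If $(p,b)$ is a profile, so is $(p,b^z)$ for every $z\in\R^{2m}$.
\end{lemma}

\begin{proof}
Take a smooth vector field on the frame bundle whose flow $q\mapsto q^\epsilon$ varies each geodesic $\gamma_q$ by the normal Jacobi field with initial data $z$. Near a compact piece of the axis $y=0$ we have $F_{q^\epsilon}=F_q\circ\Theta_{q,\epsilon}$. Here $\Theta$ is smooth in all variables, $\Theta_{q,0}$ is the identity, and $\partial_\epsilon\Theta_{p,\epsilon}(t,0)=(0,J_z(t))$ at $\epsilon=0$. Suppose that $(p_k,\eps_k)$ produces $(p,b)$, and write $\Theta_{p_k,\eps_k}(t,\eps_ky)=(t_k,\eps_ky_k)$. By Taylor's formula, $(t_k,y_k)\to(t,y+J_z(t))$ in $C^1_{\rm loc}$. A change of variables shows that $(p_k^{\eps_k},\eps_k)$ produces $(p,b^z)$.
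\end{proof}

For $\phi(\sigma,y)$ in $L^2(\R\times\R^m)^n$, define the wave packet $I_k(t)\phi\in L^2(M)^n$ by
\[
(I_k(t)\phi)\big(F_{p_k}(t+\eps_k\sigma,\eps_ky)\big)=\eps_k^{-d/2}e^{i\sigma/\eps_k}\phi(\sigma,y)\qquad\text{for }|(\sigma,y)|\le\eps_k^{-1/2},
\]
and by zero elsewhere. The operators $I_k(t)$ are uniformly bounded, $\|I_k(t)\phi\|\to\|\phi\|$, and $I_k(t)\phi\to0$ weakly. For a function $c$ on $M$,
\begin{equation}\label{eq:mult}
c\,I_k(t)\phi=I_k(t)\big(c^{(k)}(t+\eps_k\sigma,y)\,\phi\big).
\end{equation}
The shift by $\eps_k\sigma$ does not affect weak-$*$ limits in $(t,\sigma,y)$, because translations are continuous in $L^1$. We let $U_t(p,b)$ act in $y$, with $\sigma$ as a parameter.

\begin{proposition}\label{pr:packet}
Suppose that $a^{(k)}\to b$ weak-$*$. For every $\phi$ and $T>0$, uniformly for $t\in[0,T]$ and with errors in $L^2(M)^n$,
\begin{align}
e^{-it\Lambda}I_k(0)\phi&=I_k(t)U_t^0\phi+o(1),\label{eq:free}\\
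V(t)I_k(0)\phi&=I_k(t)U_t(p,b)\phi+o(1).\label{eq:damped}
\end{align}
\end{proposition}

\begin{proof}
Formula \eqref{eq:free} is the classical beam construction \cite{Ra,CR}, and we recall the computation. Write $\eps=\eps_k$. In Fermi coordinates $(s,y)$,
\[
g^{00}=1+\langle R_{p_k}(s)y,y\rangle+O(|y|^3),\qquad g^{0j}=O(|y|^2),\qquad g^{ij}=\delta_{ij}+O(|y|^2).
\]
Hence $Z=\Lambda^2-\eps^{-4}$ satisfies $ZI_k(t)\varphi=\eps^{-2}I_k(t)P_k\varphi$ for $\varphi\in C_c^\infty$ and large $k$, where
\[
P_k=2\eps^{-1}D_\sigma+D_\sigma^2+2\mathcal H_{p_k}(t)+\eps P_k'
\]
and $P_k'$ is a differential operator with coefficients bounded in $C^\infty_{\rm loc}$. For $x\ge-1$ we have $|\sqrt{1+x}-1-x/2+x^2/8|\le C|x|^3$. Apply this to $\eps^4Z$ by the spectral theorem. Since $\eps^{10}\|Z^3I_k(t)\varphi\|=O(\eps)$, we find
\[
\Lambda I_k(t)\varphi=I_k(t)\big(\eps^{-2}+\tfrac12P_k-\tfrac18\eps^2P_k^2\big)\varphi+O(\eps)
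=I_k(t)\big(\eps^{-2}+\eps^{-1}D_\sigma+\mathcal H_p(t)\big)\varphi+o(1).
\]
Also $\partial_tI_k(t)\varphi=-iI_k(t)(\eps^{-2}+\eps^{-1}D_\sigma)\varphi$. Thus, for $\varphi(t,\sigma,y)$ smooth with compact support,
\[
(\partial_t+i\Lambda)I_k(t)\varphi(t)=I_k(t)(\partial_t+i\mathcal H_p)\varphi(t)+o(1).
\]
For $\phi\in\mathcal S$, take for $\varphi(t)$ the function $U^0_t\phi$ cut off smoothly outside a large ball. Duhamel's formula gives \eqref{eq:free} with an additional error that vanishes as the ball grows. By density and uniform boundedness, \eqref{eq:free} holds for all $\phi$, uniformly on compact subsets of $L^2$.

Now put $\phi(t)=U_t(p,b)\phi$ and $g_k(t)=a^{(k)}(t+\eps_k\sigma,y)\phi(t)$. Then $g_k\to b\,\phi(\cdot)$ weakly in $L^2((0,T)\times\R^d)$. We claim that for every $\nu>0$ one can write $g_k=g_k'+g_k''$, where all the $g_k'(t)$ lie in one compact subset of $L^2$ and $\limsup_k\int_0^T\|g_k''\|\dd t\le\nu$.

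Indeed, define $g'_k$ by replacing $a$ with $a_{\delta\eps_k}$. The multipliers are then bounded and locally uniformly Lipschitz in $(\sigma,y)$, which gives the compactness. By Lemma \ref{le:reg}, the upper limit is at most
\[
T\eta\|\phi\|+\|a\|\Big(T\sup_{\omega\in\mathcal W(\delta)}\int_0^T\!\!\int\omega\,|\phi(t)|^2\Big)^{1/2}.
\]
By \eqref{eq:sparse} and $0\le\omega\le1$, this is small if we choose first $\eta$ and then $\delta$ small.

The claim has two consequences. First, we may apply \eqref{eq:free} to $(U_s^0)^*g_k(s)$ under an integral in $s$. Second, the sequence $\int_0^t(U_s^0)^*g_k(s)\dd s$ is relatively compact, so its weak convergence is strong. It is also uniform in $t$, by equicontinuity. Using \eqref{eq:mult}, we get
\begin{align*}
\int_0^te^{is\Lambda}aI_k(s)\phi(s)\dd s
&=I_k(0)\int_0^t(U^0_s)^*b(s)\phi(s)\dd s+o(1)\\
&=I_k(0)\big(\phi-(U_t^0)^*\phi(t)\big)+o(1)
=I_k(0)\phi-e^{it\Lambda}I_k(t)\phi(t)+o(1).
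\end{align*}
So $I_k(t)\phi(t)$ satisfies, up to $o(1)$, the integral equation of $V(t)I_k(0)\phi$. Gronwall's lemma gives \eqref{eq:damped}.
\end{proof}

\section{Estimation of the best decay rate}\label{s:rate}

We first reduce the problem to the computation of $\|V(T)\|_\ess$ for a fixed $T>0$. Wave packets bound this norm from below, which bounds $\alpha$ from above. The opposite inequality is the main step.

\begin{lemma}\label{le:half}
For every $t\ge0$ we have $\|e^{tA_a}\|_\ess=\|V(t)\|_\ess$.
\end{lemma}

\begin{proof}
The change of unknowns $v_\pm=\partial_tu\mp i\Lambda u$ is a multiple of a unitary map from $H$ to $L^2(M)^{2n}$. It turns \eqref{eq:wave} into
\[
\partial_tv_\pm=(\mp i\Lambda-a)v_\pm-av_\mp+\tfrac i2\Lambda^{-1}(v_+-v_-).
\]
Let $S(t)$ be the propagator of this system, let $B$ be the bounded operator formed by the last two terms, and let $S_0(t)=V(t)\oplus V(t)^*$. It suffices to show that $S(t)-S_0(t)$ is compact. We have
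\[
S(t)-S_0(t)=S_1(t)+\int_0^tS(t-s)BS_1(s)\dd s,\qquad S_1(t)=\int_0^tS_0(t-s)BS_0(s)\dd s .
\]
A strong integral of a bounded family of compact operators is compact, as one sees by testing on weakly null sequences. Since $\Lambda^{-1}$ is compact, we only have to treat $Y=\int_0^tV(t-s)aV(s)^*\dd s$ and the similar operator with $V$ and $V^*$ exchanged.

For $f,f'\in H^1$, differentiate $\langle aV(s)^*f,V(t-s)^*f'\rangle$ in $s$ and integrate over $[0,t]$. This shows that $\langle Y\Lambda f,f'\rangle+\langle Yf,\Lambda f'\rangle=\langle Y_1f,f'\rangle$ with $Y_1$ bounded. Hence $Y=\int_0^\infty e^{-s\Lambda}Y_1e^{-s\Lambda}\dd s$, which is compact.
\end{proof}

Let $\omega_\ess=\lim_{t\to\infty}t^{-1}\ln\|e^{tA_a}\|_\ess$. We use the following result \cite[Corollary IV.2.11]{EN}. The growth bound of a $C_0$-semigroup is the maximum of $\omega_\ess$ and the spectral bound of its generator. Moreover, for $w>\omega_\ess$, the spectrum of the generator in $\{\operatorname{Re}\lambda\ge w\}$ is finite.

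Apply this on the quotient of $H$ by the constant solutions, where $\sqrt E$ is an equivalent norm. Passing to the quotient changes neither $\omega_\ess$ nor the nonzero eigenvalues, and the resolvent stays compact. If $0$ is an eigenvalue on the quotient, then $\Delta u_0=2ac$ for some $u_0$ and some constant vector $c\ne0$. Integration gives $\int\langle ac,c\rangle=0$, so $ac=0$ almost everywhere. The products of $c$ with Laplace eigenfunctions then give undamped modes, and $D_0=0$. The spectral bound on the quotient is thus $D_0$ in all cases, and
\begin{equation}\label{eq:abstract}
\alpha=2\min\{-D_0,-\omega_\ess\},\qquad D_\infty\le\omega_\ess .
\end{equation}

\subsection{Upper bound for $\alpha$}

Let $(p,b)$ be a profile and $\|\phi\|=1$. The packets $I_k(0)\phi$ tend weakly to zero and their norms tend to one. By \eqref{eq:damped}, $\|V(T)I_k(0)\phi\|\to\|U_T(p,b)\phi\|$. Taking the supremum over $\phi$ and over the profiles gives
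\begin{equation}\label{eq:easy}
\|V(T)\|_\ess\ge e^{-TQ(T)} .
\end{equation}

\subsection{Lower bound for $\alpha$}

We must show that $\|V(T)\|_\ess$ is nearly attained on wave packets. The tool is an abstract lemma in the spirit of the IMS localization formula and of the norm localization used for limit operators \cite{LS}.

\begin{lemma}\label{le:loc}
Given $N$, $C_1$ and $\nu>0$, there is $K$ with the following property. Let $A$ be a contraction on a Hilbert space. Let $X_1,\dots,X_N$ be self-adjoint operators whose domains have a dense intersection $\mathcal D$, invariant under every $e^{isX_j}$. Assume that
\[
\|[e^{isX_j},A]\|\le C_1|s|,\qquad \|[e^{isX_j},X_l]\|\le C_1|s|\qquad\text{for all }s,j,l .
\]
Then there are a unit vector $f\in\mathcal D$ and $c\in\R^N$ such that $\|Af\|^2\ge\|A\|^2-\nu$ and $\|(X_j-c_j)f\|\le K$ for all $j$.
\end{lemma}

\begin{proof}
Let $\tau=\nu/8$ and choose a unit vector $f_0\in\mathcal D$ with $\|Af_0\|\ge\|A\|-\tau$. Fix $\vartheta\in C_c^\infty(\R^N)$ with $\|\vartheta\|_{L^2}=1$, supported where $C_1\sum|s_j|\le\tau$. Put
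\[
\Psi(s)=\vartheta(s)\,e^{is_1X_1}\cdots e^{is_NX_N}f_0 .
\]
This is a unit vector in the space of square integrable vector functions of $s$. Commuting $A$ and $X_j$ through the exponentials gives
\[
\|A\Psi\|^2\ge\|A\|^2-4\tau,\qquad \sum_j\|(X_j-D_{s_j})\Psi\|^2\le K_0:=\sum_j(\|\partial_j\vartheta\|+\tau)^2 .
\]
By Plancherel's theorem, the Fourier transform $\widehat\Psi$ satisfies
\[
\int\bigg(\frac{\|A\|^2\|\widehat\Psi(c)\|^2-\|A\widehat\Psi(c)\|^2}{4\tau}+\frac1{K_0}\sum_j\|(X_j-c_j)\widehat\Psi(c)\|^2\bigg)\dd c\le2\int\|\widehat\Psi(c)\|^2\dd c .
\]
So at some $c$ with $\widehat\Psi(c)\ne0$, the integrand on the left is at most $2\|\widehat\Psi(c)\|^2$. Both of its terms are nonnegative. Take $f=\widehat\Psi(c)/\|\widehat\Psi(c)\|$ and $K=\sqrt{2K_0}$.
\end{proof}

\paragraph{Localization in frequency.}
Fix $\chi\in C_c^\infty((\frac12,2);[0,1])$ equal to $1$ near $1$, and put $\chi_h=\chi(h\Lambda)$. For $s,t\ge0$, the operator $V(s)$ commutes with $V(t)$, and $\|V(s)-e^{-is\Lambda}\|\le\|a\|s$. Hence, for $t\ge0$ and all real $s$,
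\begin{equation}\label{eq:freq}
\|[e^{is\Lambda},V(t)]\|\le2\|a\||s|,\qquad \|[\chi_h,V(t)]\|\le Ch .
\end{equation}
The second bound follows from the first by Fourier inversion.

Let $\Pi_j=\mathbf 1_{[j,\infty)}(\Lambda)$. Then $\|V(T)\Pi_j\|\ge\|V(T)\|_\ess$, which is positive because $V(T)$ is invertible. Apply Lemma \ref{le:loc} to $A=V(T)\Pi_j$ and $X_1=\Lambda$, with $\nu$ small, and apply $\Pi_j$ to the resulting vector. We get numbers $c_j$ and vectors $f_j=\Pi_jf_j$ with
\[
\|f_j\|\le1,\qquad\|(\Lambda-c_j)f_j\|\le K,\qquad\|V(T)f_j\|^2\ge\|V(T)\|_\ess^2-\nu>0 .
\]
These force $c_j\to\infty$ and $\|(1-\chi_{1/c_j})f_j\|\le CK/c_j$. As $\nu$ is arbitrary,
\begin{equation}\label{eq:dyadic}
\|V(T)\|_\ess\le\limsup_{h\to0}\|V(T)\chi_h\| .
\end{equation}

\paragraph{Localization in phase space.}
We use the usual semiclassical calculus \cite{Zw}, with scalar symbols $q\in C_c^\infty(T^*M\setminus0)$ and a quantization $\Op_h$ which is self-adjoint on real symbols. The operator $\chi_h$ belongs to this calculus, with principal symbol $\chi(|\xi|)$. Call a family of contractions $B_h$ \emph{almost local} if $\|[B_h,\Op_h(q)]\|=O(\sqrt h)$ for each such $q$.

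\begin{proposition}\label{pr:attain}
Let $B_h$ be almost local and let $0<\nu<\mu:=\limsup_{h\to0}\|B_h\chi_h\|$. There are $h_k\to0$, frames $p_k\to p$, scales $\eps_k$ with $\sqrt{h_k}/\eps_k\to\ell\in[\frac12,2]$, and a unit vector $\phi$, such that $f_k=I_k(0)\phi$ satisfies
\[
\chi_{h_k}f_k=\chi(\ell^2)f_k+o(1),\qquad\liminf_k\|B_{h_k}\chi_{h_k}f_k\|\ge\mu-\nu .
\]
\end{proposition}

\begin{proof}
Cover the shell $\{\frac12\le|\xi|\le2\}$ by finitely many open sets $O_l$. Choose them so that there are real $\theta_l\in C_c^\infty(T^*M\setminus0)$, equal to $1$ on $O_l$, each supported above one chart. Let $q=(q_1,\dots,q_N)$ list all the functions $\theta_l$, $\theta_lx_i$, $\theta_l\xi_i$, where $(x,\xi)$ are the canonical coordinates of the chart of $\theta_l$. If $\rho$ lies in the shell and $q(\rho')=q(\rho)$, then $\rho'=\rho$.

Lemma \ref{le:loc} applies to $A=B_h\chi_h$ and $X_j=h^{-1/2}\Op_h(q_j)$, with $C_1$ independent of $h$. Along a sequence $h=h_k$ we obtain unit vectors $u_k$ and points $c^k\to c$ in $\R^N$ such that
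\begin{equation}\label{eq:near}
\|B_h\chi_hu_k\|\ge\mu-\nu,\qquad\|(\Op_h(q_j)-c_j^k)u_k\|\le K\sqrt h .
\end{equation}
After extraction, $(u_k)$ has a semiclassical measure. By \eqref{eq:near}, this measure charges the shell and is supported in $\{q=c\}$. So it is supported at a single point $\rho$ of the shell, lying in some $O_l$. Its mass is one, because $\Op_h(\theta_l)u_k-u_k\to0$. In particular $\chi_hu_k=\chi(\ell^2)u_k+o(1)$, where $\ell^2$ is the length of the covector $\rho$.

Let $(x^k,\xi^k)\to\rho$ be the points whose coordinates are the entries of $c^k$ corresponding to $\theta_lx_i$ and $\theta_l\xi_i$. Apply to $u_k$ a pseudodifferential cutoff equal to $1$ near $\rho$ and supported in a small part of $O_l$. We get $v_k=u_k+o(1)$, supported in a small ball, and \eqref{eq:near} gives
\[
\|(x_i-x_i^k)v_k\|+\|(hD_{x_i}-\xi_i^k)v_k\|=O(\sqrt h).
\]
Choose convergent frames $p_k$ at $x^k$ with $e_0$ dual to $\xi^k/|\xi^k|$, and put $\eps_k^2=h_k/|\xi^k|$. If $s$ is the first Fermi coordinate of $p_k$, then $|\xi^k|\,\mathrm ds=\sum\xi_i^k\,\mathrm dx_i+O(|x-x^k|)$. Hence
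\[
\big\||x-x^k|\,v_k\big\|=O(\eps_k),\qquad\|\nabla(e^{-is/\eps_k^2}v_k)\|=O(\eps_k^{-1}).
\]
Consider the functions $\phi_k=\eps_k^{d/2}e^{-i\sigma/\eps_k}v_k(F_{p_k}(\eps_k\sigma,\eps_ky))$, extended by zero outside the Fermi chart. They are bounded in $H^1(\R^d)$, and $|(\sigma,y)|\phi_k$ is bounded in $L^2$. A subsequence therefore converges in $L^2$ to a unit vector $\phi$, and $u_k=I_k(0)\phi+o(1)$.
\end{proof}

Fix $\eta,\delta>0$ and take $r=\delta\sqrt h$ in Lemma \ref{le:reg}. Let $V_r(t)=e^{t(-i\Lambda-a_r)}$. The families
\begin{equation}\label{eq:families}
e^{iT\Lambda}V_r(T)\qquad\text{and}\qquad\Omega_h=\frac1T\int_0^Te^{it\Lambda}w_re^{-it\Lambda}\dd t
\end{equation}
are almost local. Indeed, the kernel of $\Op_h(q)$ is $O(h^{-d}(1+\operatorname{dist}(x,x')/h)^{-d-2})$. For $c=a_r$ or $c=w_r$, Schur's test gives $\|[c,\Op_h(q)]\|=O(h/r)=O(\sqrt h)$. By Egorov's theorem, $e^{-it\Lambda}\Op_h(q)e^{it\Lambda}=\Op_h(q_t)+O(h)$ for $t\in[0,T]$, with $q_t$ in a bounded set of symbols. So the same commutator bound holds for $e^{it\Lambda}ce^{-it\Lambda}$. This settles $\Omega_h$. For the other family, apply Gronwall's lemma to the equation $B'=-e^{it\Lambda}a_re^{-it\Lambda}B$ satisfied by $B(t)=e^{it\Lambda}V_r(t)$.

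\paragraph{Non-concentration near the jumps.}
To replace $a$ by $a_r$, we need to know that waves spend little time where $w_r$ is large. For neighborhoods of smooth submanifolds, estimates of this kind are due to Burq and Zuily \cite{BZ}. Our sets may be fractal, and we use the following result.

\begin{theo}[Du and Zhang {\cite[Corollary 1.7]{DZ}}]\label{th:DZ}
Let $d=m+1\ge2$, $1\le s\le d$ and $\epsilon>0$. Let $R\ge1$, and let $X\subset B(0,R)\subset\R^d$ be a union of lattice unit cubes, at most $\gamma\varrho^s$ of which lie in any ball of radius $\varrho\ge1$. If $f\in L^2(\R^m)$ has Fourier support in the unit ball, then
$\|e^{it\Delta}f\|_{L^2(X)}\le C_\epsilon\gamma^{1/d}R^{s/(2d)+\epsilon}\|f\|$.
\end{theo}

\begin{lemma}\label{le:nonconc}
Let $\mathcal N(\delta)$ be the supremum of $\frac1T\int_0^T\!\int\omega\,|U_t(p,0)\psi|^2\dd y\dd t$ over all frames $p$, all $\omega\in\mathcal W(\delta)$ and all unit $\psi\in L^2(\R^m)$. Then $\mathcal N(\delta)\to0$ as $\delta\to0$.
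\end{lemma}

\begin{proof}
If $m=0$, letting $\varrho\to\infty$ in \eqref{eq:sparse} gives $\omega=0$. Assume $m\ge1$.

\emph{Step 1.} Fix $K'$. We claim that
\begin{equation}\label{eq:DZ}
\frac1L\int_0^L\!\!\int_{|y|\le K'L}\omega\,|e^{it\Delta/2}f|^2\dd y\dd t\longrightarrow0\qquad\text{as }L\to\infty,
\end{equation}
uniformly for $\omega\in\mathcal W(1)$ and for $\|f\|\le1$ with Fourier support in $B(0,K')$. After a dilation of $t$ and $y$ depending only on $K'$, we are dealing with a function $u=e^{it\Delta}f$ as in Theorem \ref{th:DZ}, on a ball of radius $O(L)$. The weight has integral $O(\varrho^{d-\kappa})$ on every ball of radius $\varrho$ in $\R^d$.

Fix $\tau>0$. Among the lattice cubes meeting the domain of integration, let $X$ be the union of those on which the integral of the weight exceeds $\tau$. Theorem \ref{th:DZ} applies with $s=d-\kappa$ and $\gamma=C/\tau$, so $X$ contributes $O_\tau(L^{-\kappa/d+2\epsilon})$ to \eqref{eq:DZ}. Every derivative of $u$ is bounded in $L^\infty_tL^2_y$. By Sobolev embedding, the sum of $\sup|u|^2$ over the other cubes is $O(L)$, and these cubes contribute $O(\tau)$. Taking $\epsilon<\kappa/(2d)$ proves \eqref{eq:DZ}.

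\emph{Step 2.} Fix $L\ge1$ and let $\delta$ be small. Cover $[0,T]$ by consecutive intervals $[t_0,t_0+L\delta^2]$, and rescale each by $(t,y)\mapsto(t_0+\delta^2t,\delta y)$. The weight becomes an element $\omega$ of $\mathcal W(1)$. The propagator becomes the propagator $\widetilde U_t$ for the curvature matrix $\delta^4R_p(t_0+\delta^2t)$. Thus $\mathcal N(\delta)\le2\sup\|A\|$, where $A$ ranges over the operators
\[
A=\frac1L\int_0^L\widetilde U_t^*\,\omega(t,\cdot)\,\widetilde U_t\dd t,\qquad 0\le A\le1 .
\]
Conjugation by $W(z)$ replaces $\omega$ by $\omega^z\in\mathcal W(1)$, formed with the rescaled Jacobi fields. For small $\delta$ these satisfy $|J_z|\le2(|z'|+L|z''|)$ on $[0,L]$. Since $\omega$ is $1$-Lipschitz in $y$, Lemma \ref{le:loc} applies to $A$ and the operators $D_{y_j}$, $y_j/L$, with $C_1=2$.

Given $\nu>0$, and after conjugating $A$ by some $W(z)$, we obtain a unit vector $f$ with
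\[
\|D_{y_j}f\|\le K,\qquad\|y_jf\|\le KL,\qquad\|A\|^2-\nu\le\|Af\|^2\le\langle Af,f\rangle .
\]
The constant $K$ does not depend on $L$ or $\delta$. For fixed $L$, such vectors $f$ form a compact set, so $\widetilde U_tf-e^{it\Delta/2}f\to0$ uniformly as $\delta\to0$.

On $[0,L]$ we have $\|y_je^{it\Delta/2}f\|\le2KL$. Hence the region $|y|>K'L$ carries mass $O((K/K')^2)$, and so do the frequencies outside $B(0,K')$. By \eqref{eq:DZ},
\[
\limsup_{\delta\to0}\mathcal N(\delta)^2\le4\nu+C(K/K')^2+o_{L\to\infty}(1).
\]
Let $L\to\infty$, then $K'\to\infty$, then $\nu\to0$.
\end{proof}

\begin{proposition}\label{pr:hard}
For every $T>0$ we have $\|V(T)\|_\ess\le e^{-TQ(T)}$.
\end{proposition}

\begin{proof}
Fix $\eta>0$ and keep $r=\delta\sqrt h$. We first show that
\begin{equation}\label{eq:Omega}
\mu(\delta):=\limsup_{h\to0}\|\Omega_h\chi_h\|\longrightarrow0\qquad\text{as }\delta\to0 .
\end{equation}
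If $\mu(\delta)>0$, let $f_k=I_k(0)\phi$ be given by Proposition \ref{pr:attain} for the family $\Omega_h$. Along a subsequence, $w_{r_k}^{(k)}$ converges weak-$*$ to some $\omega\in\mathcal W(\ell\delta)$. Since $0\le\Omega_h\le1$, formulas \eqref{eq:free} and \eqref{eq:mult} give
\[
(\mu(\delta)-\nu)^2\le\lim_k\langle\Omega_{h_k}f_k,f_k\rangle=\frac1T\int_0^T\!\!\int\omega\,|U^0_t\phi|^2\dd\sigma\dd y\dd t\le\mathcal N(\ell\delta).
\]
As $\ell\le2$, Lemma \ref{le:nonconc} yields \eqref{eq:Omega}.

Next we compare $V$ with $V_r$. By the Cauchy--Schwarz inequality,
\[
\int_0^T\|w_re^{-it\Lambda}\chi_hf\|\dd t\le T\|\Omega_h\chi_h\|^{1/2}\|f\| .
\]
Apply this to each term of $\chi_hV(t)f=e^{-it\Lambda}\chi_hf-\int_0^te^{-i(t-s)\Lambda}\chi_haV(s)f\dd s$. Together with \eqref{eq:freq}, it gives
\[
\int_0^T\|w_rV(t)\chi_hf\|\dd t\le C\big(\|\Omega_h\chi_h\|^{1/2}+h\big)\|f\|,
\]
with $C$ independent of $\delta$. Now $V_r(T)-V(T)=\int_0^TV_r(T-t)(a-a_r)V(t)\dd t$. By \eqref{eq:reg} and \eqref{eq:Omega}, we can fix $\delta$ so small that
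\begin{equation}\label{eq:compare}
\limsup_{h\to0}\|(V_r(T)-V(T))\chi_h\|\le2T\eta .
\end{equation}

Finally, let $f_k=I_k(0)\phi$ be given by Proposition \ref{pr:attain} for the first family in \eqref{eq:families}. The proposition applies because $V_r(T)^{-1}$ is uniformly bounded, so that $\mu>0$. After extraction, $a^{(k)}$ converges and defines a profile $(p,b)$. Using \eqref{eq:dyadic}, then \eqref{eq:compare} twice, and then \eqref{eq:damped}, we get
\begin{align*}
\|V(T)\|_\ess&\le\liminf_k\|V_{r_k}(T)\chi_{h_k}f_k\|+2T\eta+\nu\\
&\le\lim_k\|V(T)f_k\|+4T\eta+\nu=\|U_T(p,b)\phi\|+4T\eta+\nu .
\end{align*}
Since $\eta$ and $\nu$ are arbitrarily small, the proof is complete.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:main} and proof of Theorem \ref{th:stab}}

Lemma \ref{le:half}, inequality \eqref{eq:easy} and Proposition \ref{pr:hard} prove (i). The essential norm is submultiplicative, so $tQ(t)$ is superadditive, and it is nonnegative. Hence $Q(t)$ converges to its supremum, which is $-\omega_\ess$. The formula for $\alpha$ and (ii) now follow from \eqref{eq:abstract}.

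Under the hypothesis of (iii), dominated convergence shows that every profile is $b(t,y)=a(\gamma_p(t))$. Then $U_t(p,b)=G_t(p)U_t^0$, whose norm is $|G_t(p)|$. This completes the proof of Theorem \ref{th:main}.

\medskip
Let now $n=1$. For Theorem \ref{th:stab} we need an observability inequality for $U_t^0$, uniform over the profiles. It rests on a unique continuation property for tempered solutions.

\begin{lemma}\label{le:ucp}
Let $m\ge1$ and $\psi\in\mathcal S'(\R^m)$. If $U_t(p,0)\psi$ vanishes on a fixed ball for all $t$ in a set $\mathcal E$ of positive measure, then $\psi=0$.
\end{lemma}

\begin{proof}
Write the ball as $B(y_0,4\varrho)$. Moving $p$ along its geodesic, we may assume that $0$ is a density point of $\mathcal E$. Let $Y$ be the matrix solution of $Y''+R_pY=0$ with $Y(0)=\mathrm{Id}$ and $Y'(0)=0$. Put
\[
\Gamma(t)=\int_0^t(Y^{\mathsf T}Y)^{-1}\dd s=t\,\mathrm{Id}+O(t^3),\qquad v_t=e^{-i\langle\Gamma(t)D,D\rangle/2}\psi .
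\]
For small $t$, substitution in the equation gives the lens transform
\[
(U_t^0\psi)(Y(t)y)=(\det Y(t))^{-1/2}e^{i\langle Y'(t)y,Y(t)y\rangle/2}\,v_t(y).
\]
So for small $t\in\mathcal E$ the distributions $v_t$ vanish on $B(y_0,3\varrho)$. They are also bounded in $\mathcal S'$.

Take $\varphi\in C_c^\infty(B(y_0,\varrho))$ and put $\Psi(\zeta)=(e^{i\zeta\Delta/2}\psi)(\varphi)$. This function is holomorphic and polynomially bounded on $\operatorname{Im}\zeta<0$. Let $\tau$ be small and $t\in\mathcal E\cap[-\tau,\tau]$. Then
\[
\Psi(t-i\tau^2)=v_t\big(e^{-\tau^2\langle SD,D\rangle/2}\varphi\big),\qquad S=\mathrm{Id}+i\tau^{-2}(t\,\mathrm{Id}-\Gamma(t))=\mathrm{Id}+O(\tau).
\]
The operator applied to $\varphi$ is convolution with $(2\pi\tau^2)^{-m/2}(\det S)^{-1/2}e^{-\langle S^{-1}y,y\rangle/(2\tau^2)}$. Outside $B(y_0,2\varrho)$, every Schwartz seminorm of this convolution is $O(e^{-c/\tau^2})$. Therefore $|\Psi(t-i\tau^2)|\le Ce^{-c/\tau^2}$.

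Choose $C'$ and $N$ so that $\Psi_1=\Psi/(C'(\zeta-i)^N)$ is bounded by $1$. Fix $\zeta_0$ in the lower half-plane. The Poisson inequality for $\ln|\Psi_1|\le0$ on $\{\operatorname{Im}\zeta<-\tau^2\}$ gives, for small $\tau$,
\[
\ln|\Psi_1(\zeta_0)|\le-c'\tau^{-2}\,|\mathcal E\cap[-\tau,\tau]| .
\]
The right side tends to $-\infty$ as $\tau\to0$, so $\Psi=0$. Taking $\zeta=-i$, we see that the real analytic function $e^{\Delta/2}\psi$ vanishes on a ball. Hence it is zero, and so is $\psi$.
\end{proof}

The next proof follows the idea of Beurling's method of weak limits of translates, which was used for time-frequency translates in \cite{GOR}. The limit is allowed to leave $L^2$, and this is why Lemma \ref{le:ucp} is stated in $\mathcal S'$.

\begin{proposition}\label{pr:obs}
Fix $T,c>0$ and a sequence of constants $(M_j)_{j\ge0}$. There is $c'>0$ such that
\[
\int_0^T\|\beta(t,\cdot)\,U_t(p,0)\psi\|^2\dd t\ge c'\|\psi\|^2\qquad\text{for all }\psi\in L^2(\R^m),
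\]
whenever $p$ is a frame and $\beta\ge0$ is a measurable function, smooth in $y$, satisfying
\[
|\nabla_y^j\beta|\le M_j\ \text{ for all }j,\qquad\int_0^T\!\!\int_{|y|\le1}\beta^z\dd y\dd t\ge c\ \text{ for all }z\in\R^{2m}.
\]
\end{proposition}

\begin{proof}
For $m=0$ this is the Cauchy--Schwarz inequality. Let $m\ge1$. Suppose that there are admissible $p_k,\beta_k$ and unit vectors $\psi_k$ for which the left side is at most $\nu_k$, where $0<\nu_k\to0$.

List the normalized Hermite functions $\mathsf h_1,\mathsf h_2,\dots$ by increasing degree, and put $\|f\|_*^2=\sum j^{-2}|\langle f,\mathsf h_j\rangle|^2$. Convergence or boundedness for this norm implies the same in $\mathcal S'$. Moyal's identity states that
\[
\int_{\R^{2m}}|\langle W(z)^*f,\mathsf h_j\rangle|^2\dd z=(2\pi)^m\|f\|^2 .
\]
Let $\psi_k^z=W(z)^*\psi_k$. With $U^0_t$ and $\Phi_t$ taken for the frame $p_k$, we have $\beta_k^zU_t^0\psi_k^z=W(\Phi_tz)^*\beta_kU^0_t\psi_k$. Since $\Phi_t$ preserves volume and $\sum j^{-2}<2$,
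\[
\int\Big(\|\psi_k^z\|_*^2+\frac1{\nu_k}\int_0^T\|\beta_k^zU_t^0\psi_k^z\|_*^2\dd t\Big)\dd z<4(2\pi)^m=4\int|\langle\psi_k^z,\mathsf h_1\rangle|^2\dd z .
\]
The same strict inequality holds between the integrands at some point $z_k$. Put $f_k=\psi_k^{z_k}/\langle\psi_k^{z_k},\mathsf h_1\rangle$ and $\tilde\beta_k=\beta_k^{z_k}$. Then
\[
\langle f_k,\mathsf h_1\rangle=1,\qquad\|f_k\|_*\le2,\qquad\int_0^T\|\tilde\beta_kU_t(p_k,0)f_k\|_*^2\dd t\le4\nu_k .
\]
After extraction, $p_k\to p$, $f_k\to f\ne0$ in $\mathcal S'$, and $\tilde\beta_k\to\beta$ weak-$*$. The function $\beta\ge0$ obeys the same derivative bounds, and its integral over $[0,T]\times B(0,1)$ is at least $c$.

Let $\varphi\in C_c^\infty((0,T)\times\R^m)$. The functions $\tilde\beta_k(t)\varphi(t)$ stay in a bounded subset of $\mathcal S$. On that subset $U_t(p_k,0)f_k\to U_t(p,0)f$ uniformly, for $t\in[0,T]$. Moreover $\tilde\beta_k\varphi\to\beta\varphi$ weakly in $L^2(0,T;H^N)$ for every $N$, with supports in a fixed compact set. We can thus pass to the limit and obtain $\int_0^T\langle U_t(p,0)f,\beta\varphi\rangle\dd t=0$.

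So $\beta(t,\cdot)U_t(p,0)f=0$ for almost every $t$. Since $\beta$ is continuous in $y$ and not zero, it is positive on one ball with rational center and radius for a set of times of positive measure. Lemma \ref{le:ucp} gives $f=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stab}]
Assume \eqref{GGCC}, and call $c$ its left side. By Lemma \ref{le:shift}, every profile $(p,b)$ satisfies
\begin{equation}\label{eq:tube}
\int_0^T\!\!\int_{|y|\le1}b^z\dd y\dd t\ge c\qquad\text{for all }z .
\end{equation}
We construct a smooth minorant of $b$. Apply Lemma \ref{le:reg} with $r_k=\delta\eps_k$ along a sequence producing $(p,b)$. After extraction, $w_{r_k}^{(k)}\to\omega\in\mathcal W(\delta)$ and $(a_{r_k}-\eta-\|a\|w_{r_k})^{(k)}\to b_1$ weak-$*$. The function $b_1$ is $C/\delta$-Lipschitz in $y$, and $b-2\eta-2\|a\|\omega\le b_1\le b$.

Mollify $b_1$ in $y$, at a scale depending only on $\eta$ and $\delta$, to get $b_2$ with $|b_2-b_1|\le\eta$. Fix a smooth function $\vartheta$ with $(s-2\eta)_+\le\vartheta(s)\le(s-\eta)_+$, and put $\beta=\vartheta(b_2)$. Then
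\[
0\le\beta\le b,\qquad\beta\ge b-5\eta-2\|a\|\omega .
\]
Choose $\eta$ and then $\delta$ small, independently of the profile. By \eqref{eq:sparse} and \eqref{eq:tube}, the function $\beta$ satisfies the hypotheses of Proposition \ref{pr:obs}, with $c/2$ and with uniform constants $M_j$.

We pass from observability to decay as in \cite{Ha}. Let $\psi(t)=U_t(p,b)\psi$ and $\mathcal I=\int_0^T\|b^{1/2}\psi(t)\|^2\dd t$. Then $\|\psi\|^2-\|\psi(T)\|^2=2\mathcal I$, and Duhamel's formula gives $\|U_t^0\psi-\psi(t)\|^2\le C\mathcal I$ on $[0,T]$. Hence
\[
c'\|\psi\|^2\le\int_0^T\|\beta U_t^0\psi\|^2\dd t\le C\mathcal I .
\]
So $\|U_T(p,b)\|$ is bounded away from $1$, uniformly over the profiles, and $Q_\infty\ge Q(T)>0$.

By Theorem \ref{th:main}(ii), $D_\infty<0$. Thus $D_0=0$ would require an eigenvalue $i\lambda$ with $\lambda$ real and nonzero, that is, a solution $u\ne0$ of $(-\Delta-\lambda^2+2i\lambda a)u=0$. Pairing with $u$ gives $au=0$. Then $u$ is a Laplace eigenfunction which vanishes on $\{a>0\}$, a set of positive measure. This is impossible, since nodal sets have measure zero. Therefore $D_0<0$ and $\alpha>0$.

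The converse is due to Burq and G\'erard, and it also follows from Theorem \ref{th:main}. Suppose that \eqref{GGCC} fails for every $T$. Fix $T$, and take $p_k\to p$ and $\eps_k\to0$ for which the integrals $\nu_k$ in \eqref{GGCC} tend to zero. Choose $\theta_k\to0$ with $\theta_k^{-m}\nu_k\to0$. A subsequence of $(p_k,\theta_k\eps_k)$ produces a profile which vanishes on $[0,T]\times\R^m$. So $Q(T)=0$ for every $T$, and $\alpha=0$.
\end{proof}

\section{Behavior of $Q_\infty$}\label{s:behavior}

Let $d=2$ and let $\Sigma\subset M$ be a finite union of compact geodesic segments. Assume that $a$ is uniformly continuous on each component of $M\setminus\Sigma$. Such a damping term is tame. For a frame $p$, the limits $a_\pm(t)=\lim_{y\to0^\pm}a(F_p(t,y))$ exist outside a discrete set of times. Put
\[
b_p(t,y)=a_+(t)\mathbf 1_{y>0}+a_-(t)\mathbf 1_{y<0}.
\]

\begin{proposition}\label{pr:polygon}
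In this setting, for any $n$, we have $e^{-tQ(t)}=\sup_p\|U_t(p,b_p)\|$.
\end{proposition}

\begin{proof}
The constant sequence $p_k=p$ shows that $(p,b_p)$ is a profile. Conversely, let $(p_k,\eps_k)$ produce a profile $(p,b)$. We use the Fermi coordinates of $p$. After extraction, the geodesic equation shows that $\gamma_{p_k}(t)$ has normal coordinate $\mu_k(J(t)+o(1))$, where $0\le\mu_k\to0$ and $J$ is a nonzero Jacobi field. The point $F_{p_k}(t,\eps_ky)$ then has coordinates
\[
\big(t+o(1),\ \mu_k(J(t)+o(1))+\eps_k(y+o(1))\big).
\]
For $t$ outside a discrete set, either $\gamma_p(t)\notin\Sigma$, or $\Sigma$ coincides with the axis $y=0$ near $\gamma_p(t)$. We may assume that $\mu_k/\eps_k\to\mu\in[0,\infty]$.

If $\mu<\infty$, then $b(t,y)=b_p(t,y+\mu J(t))$, and $\|U_t(p,b)\|=\|U_t(p,b_p)\|$ by \eqref{eq:cov}. If $\mu=\infty$, then $b(t,y)=a_{\operatorname{sgn}J(t)}(t)$, because the zeros of $J$ are isolated. This is the almost everywhere limit of $b_p(t,y+sJ(t))$ as $s\to\infty$. By Duhamel's formula and dominated convergence, $U_t(p,b)$ is then a strong limit of operators of norm $\|U_t(p,b_p)\|$, so its norm is no larger.
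\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:hemisphere}]
On $S^2$ we have $F_p(t+\pi,-y)=-F_p(t,y)$, and $a(x)+a(-x)=1$ almost everywhere. So for $T=2\pi$ the integral in \eqref{GGCC}, taken for $\lambda a$, equals $2\pi\lambda$. By Theorems \ref{th:stab} and \ref{th:main}, $\alpha(\lambda a)$ and $Q_\infty(\lambda a)$ are positive.

Along the equator $R_p=1$ and, for a suitable frame, $b_p=\lambda\mathbf 1_{y>0}$. Hence
\[
U_t(p,b_p)=e^{-itP_\lambda},\qquad P_\lambda=\tfrac12(-\partial_y^2+y^2)-i\lambda\mathbf 1_{y>0}.
\]
If $P_\lambda u=\zeta u$ with $\|u\|=1$, it follows that
\begin{equation}\label{eq:eig}
Q_\infty(\lambda a)\le-\operatorname{Im}\zeta=\lambda\int_0^\infty|u|^2\dd y .
\end{equation}

We look for an eigenvalue that stays bounded as $\lambda\to\infty$. Let $f_\lambda\to f$ weakly in $L^2(\R)$ along a sequence $\lambda\to\infty$, and put $v_\lambda=P_\lambda^{-1}f_\lambda$. The real and imaginary parts of $\langle P_\lambda v_\lambda,v_\lambda\rangle$ show that $v_\lambda'$ and $yv_\lambda$ are bounded in $L^2$, and that $\int_0^\infty|v_\lambda|^2=O(1/\lambda)$. So $v_\lambda$ converges strongly to the function which vanishes for $y\ge0$ and solves $\frac12(-v''+y^2v)=f$ for $y<0$. Thus $P_\lambda^{-1}$ converges in norm to the inverse of the Dirichlet oscillator on $(-\infty,0)$, extended by zero. This oscillator has the isolated eigenvalue $3/2$. Therefore $P_\lambda$ has an eigenvalue $\zeta_\lambda\to3/2$.

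Let $u$ be a corresponding unit eigenfunction. The equation on $[-1,0]$ gives $|u'(0)|\le C$. Multiplying the equation by $\bar u$ and integrating over $(0,\infty)$ gives
\[
\frac12\int_0^\infty\big(|u'|^2+y^2|u|^2\big)-(i\lambda+\zeta_\lambda)\int_0^\infty|u|^2=-\frac12u'(0)\overline{u(0)} .
\]
Put $S=\int_0^\infty(|u'|^2+\lambda|u|^2)$. For large $\lambda$, the imaginary and real parts of this identity give $S\le C|u(0)|$. On the other hand, $|u(0)|^2\le2\int_0^\infty|uu'|\le\lambda^{-1/2}S$. Hence $S\le C\lambda^{-1/2}$, and \eqref{eq:eig} concludes the proof.
\end{proof}

\begin{thebibliography}{BLR}\small
\bibitem[BLR]{BLR} C. Bardos, G. Lebeau, J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, \emph{SIAM J. Control Optim.} 30 (1992).
\bibitem[Bu]{Bu} N. Burq, Control and stabilization from geodesic domains, lecture slides, Universit\'e Paris-Nord, 2017.
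\bibitem[BG]{BG} N. Burq, P. G\'erard, Stabilisation of wave equations on the torus with rough dampings, \emph{Pure Appl. Anal.} 2 (2020), arXiv:1801.00983.
\bibitem[BZ]{BZ} N. Burq, C. Zuily, Concentration of Laplace eigenfunctions and stabilization of weakly damped wave equation, arXiv:1503.02058.
\bibitem[CR]{CR} M. Combescure, D. Robert, \emph{Coherent States and Applications in Mathematical Physics}, Springer, 2012.
\bibitem[DZ]{DZ} X. Du, R. Zhang, Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions, \emph{Ann. of Math.} 189 (2019), arXiv:1805.02775.
\bibitem[EN]{EN} K.-J. Engel, R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.
\bibitem[GOR]{GOR} K. Gr\"ochenig, J. Ortega-Cerd\`a, J. L. Romero, Deformation of Gabor systems, \emph{Adv. Math.} 277 (2015).
\bibitem[Ha]{Ha} A. Haraux, Une remarque sur la stabilisation de certains syst\`emes du deuxi\`eme ordre en temps, \emph{Portugal. Math.} 46 (1989).
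\bibitem[HPT]{HPT} E. Humbert, Y. Privat, E. Tr\'elat, Observability properties of the homogeneous wave equation on a closed manifold, arXiv:1607.01535.
\bibitem[JS]{JS} B. Jaye, R. Sethi, Quantitative uniqueness and rough damping on $\mathbb T^2$, arXiv:2608.27544.
\bibitem[Kl]{Kl} G. Klein, Best exponential decay rate of energy for the vectorial damped wave equation, arXiv:1707.07893.
\bibitem[KT]{KT} H. Koch, D. Tataru, On the spectrum of hyperbolic semigroups, \emph{Comm. Partial Differential Equations} 20 (1995).
\bibitem[Le]{Le} G. Lebeau, \'Equation des ondes amorties, in \emph{Algebraic and Geometric Methods in Mathematical Physics} (Kaciveli, 1993), Kluwer, 1996.
\bibitem[LS]{LS} M. Lindner, M. Seidel, An affirmative answer to a core issue on limit operators, \emph{J. Funct. Anal.} 267 (2014).
\bibitem[Ra]{Ra} J. Ralston, Gaussian beams and the propagation of singularities, in \emph{Studies in Partial Differential Equations}, MAA, 1982.
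\bibitem[RT]{RT} J. Rauch, M. Taylor, Exponential decay of solutions to hyperbolic equations in bounded domains, \emph{Indiana Univ. Math. J.} 24 (1974).
\bibitem[Ro]{Ro} M. Rouveyrol, Stabilization of the wave equation on larger-dimension tori with rough dampings, arXiv:2303.03733.
\bibitem[Zh]{Zh} H. Zhu, Stabilization of damped waves on spheres and Zoll surfaces of revolution, arXiv:1604.05218.
\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}
\end{document}
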